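\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\df}{\mathfrak d}
\newcommand{\ep}{\varepsilon}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\title[The Lifshitz-Slyozov law for Cahn-Hilliard equations]
{Lifshitz-Slyozov asymptotics\\ for Cahn-Hilliard equations\\ with polynomial or logarithmic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every small volume fraction we construct a well-mixed solution of the Cahn-Hilliard equation in $\R^3$ whose energy density is comparable to $t^{-1/3}$ for all large times. The interface width and the volume fraction are fixed, and the potential is quartic or logarithmic. In particular, the Kohn-Otto bound on the coarsening rate is attained. We also treat periodic boxes, with constants independent of their size, and draw a consequence for nonlocal equations.
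\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the late stage of phase separation in the Cahn-Hilliard equation
\begin{equation}\label{CH}
\partial_tu=\Delta\mu,\qquad \mu=-\Delta u+F'(u).
\end{equation}
Here $F$ is a double-well potential, and the dissipated energy has density $e(u)=\frac12|\nabla u|^2+F(u)$. We prove that \eqref{CH} has solutions which coarsen forever at the rate predicted by physics.

Giacomin and Lebowitz \cite{GL} derived a nonlocal version of \eqref{CH} from a lattice gas. Davoli, Scarpa and Trussardi \cite{DST} showed that nonlocal equations with $W^{1,1}$ kernels and singular potentials converge to \eqref{CH} as the kernels concentrate. Rates and degenerate mobilities were treated later \cite{AH,ES}. These results identify the model on bounded time intervals. They leave open whether it produces the growth of patterns that it is meant to describe.

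The prediction is due to Lifshitz and Slyozov \cite{LS} and to Wagner \cite{Wa}. The minority phase forms droplets, large droplets grow at the expense of small ones, and the mean radius grows like $t^{1/3}$. The energy per unit volume should thus decay like $t^{-1/3}$. Kohn and Otto \cite{KO} proved that, in a time-averaged sense, it cannot decay faster. For the sharp-interface (Mullins-Sekerka) flow at small volume fraction $\phi$, Conti, Niethammer and Otto \cite{CNO} obtained the corresponding bound $\phi t^{-1/3}$. The opposite inequality cannot hold for all solutions, since there are many stationary states. To our knowledge, no well-mixed solution of \eqref{CH} was known to satisfy it.

Two-sided results exist for reduced models. The mean-field equation of \cite{LS,Wa} has a family of self-similar solutions \cite{NP}, and Conlon \cite{Co} bounded its coarsening rate for classes of data. Eichenberg \cite{Ei} built solutions with the optimal rate for a lattice model by running it backwards. The link between \eqref{CH} and the mean-field equation passes through two limits: vanishing interface width \cite{ABC,Ch} and vanishing volume fraction \cite{Ni,NO,AF}. Both are valid on bounded intervals of rescaled time. Here neither limit is taken, and we follow one solution through infinitely many generations of droplets.

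There are two difficulties. The first is to localize the energy inequality near each droplet, uniformly in the size of the system. At the scale $R$ of a droplet, the flux $\partial_tu\nabla u$ can be estimated directly only for times of order $R^2$, whereas droplets live for times of order $R^3$. We close this gap by a Campanato iteration in time, which shows that a droplet cannot shed pieces of size $R^{2/3}$. The iteration rests on a convexity inequality with sharp leading constant. The splitting into good and bad times, and the relative perimeter, are borrowed from Fischer, Hensel, Laux and Simon \cite{FHLS}. The second difficulty is that ripening is unstable, and that long-wave errors in the mass are not damped. We treat it by a Lyapunov-Perron argument in which the extinction times depend on the time integral of $\mu$.

The initial data are special, and we make no claim about generic data. Our proof does not cover dimension two or the double-obstacle potential.

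The plan is the following. Section~\ref{sec:main} states the results and Section~\ref{sec:prelim} contains the elliptic estimates. Section~\ref{sec:drop} derives the dynamics of the droplets, and Section~\ref{sec:long} selects the initial data. Section~\ref{sec:appl} discusses nonlocal equations and the Kohn-Otto bound, and Section~\ref{sec:con} concludes.

\section{Setting and main result}\label{sec:main}

We work in three dimensions, under the following assumptions.
\begin{description}
\item[H1] $F$ is the quartic potential $(1-u^2)^2$ or the logarithmic potential
\[
\tfrac\theta2\big((1+u)\log(1+u)+(1-u)\log(1-u)\big)-\tfrac{\theta_c}2u^2,\qquad0<\theta<\theta_c.
\]
After adding a constant, changing $u$ affinely and rescaling $x$ and $t$, we may assume that $F\ge0$ vanishes exactly at $0$ and $1$, and that $\int_0^1\sqrt{2F}=\frac12$. We set $b=F''(0)$ and define $q$ by $q'=\sqrt{2F(q)}$, $q(0)=\frac12$.
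\item[H2] $\beta\in(0,4/27)$ is fixed, and $R=R(t)=(3\beta t)^{1/3}$.
\end{description}
Let $V=0$ on $(-\infty,0]$ and
\begin{equation}\label{V}
V'=3V+(1-P)/\beta\quad\text{on }(0,\infty),\qquad P=(3V)^{1/3}.
\end{equation}
This is a self-similar profile of \cite{NP}, parametrized by the remaining logarithmic lifetime. The function $P$ increases to the root of $\beta P^3=P-1$ in $(1,\frac32)$. Hence $V''=-pV'$, where $p=1/(\beta P^2)-3$ has a positive lower bound. Put $\langle g\rangle=3\int_0^\infty g(\sigma)e^{-3\sigma}d\sigma$. Integrating $(Ve^{-3\sigma})'$ gives $\langle P\rangle=1$. We set $k_\beta=3\langle P^2\rangle/(2\langle P^3\rangle)$.

A solution in $\R^3$ is a pair $u\in C_tL^2_{\rm loc}\cap L^2_{\rm loc}H^2_{\rm loc}$, $\mu\in L^2_{\rm loc}H^1_{\rm loc}$ satisfying \eqref{CH} in distributions.

\begin{theorem}\label{thm1}
Assume \textbf{H1}--\textbf{H2} and let $\vartheta\in(0,1)$. For every sufficiently small $\phi>0$ there are $t_0>0$ and a solution of \eqref{CH} in $\R^3\times[t_0,\infty)$ with the following property. For every $t\ge t_0$ and every ball $B$ of radius at least $R(t)/\sqrt\phi$,
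\begin{equation}\label{law}
(1-\vartheta)\frac{k_\beta\,\phi}{(3\beta t)^{1/3}}\le\fint_Be(u(t))\le(1+\vartheta)\frac{k_\beta\,\phi}{(3\beta t)^{1/3}}.
\end{equation}
Moreover, with $C$ depending only on $F$ and $\beta$,
\begin{equation}\label{mix}
u(t)-\phi=\Delta\Phi(t),\qquad|\Phi(t)|\le CR(t)^2,\qquad\fint_B|\nabla\Phi(t)|^2\le C\phi R(t)^2.
\end{equation}
\end{theorem}

By \eqref{mix}, $u$ has mean $\phi$ and finite $H^{-1}$ norm per unit volume. This is what we mean by well-mixed. Theorem~\ref{thm1} is deduced from its periodic version.

\begin{theorem}\label{thm2}
In the same setting there are $t_0,d_0>0$ such that, for every large power of two $n$, the torus of side $nd_0$ carries a solution with smooth initial datum which satisfies \eqref{law} and \eqref{mix} as long as $R(t)\le\sqrt\phi\,nd_0$.
\end{theorem}

On a torus we use the standard theory; see \cite{AW} for the logarithmic case. Smooth data with values in the interior of the domain of $F$ generate unique global solutions, with $u\in L^\infty H^2$ and $\partial_tu\in L^2H^1$ locally in time. Along a compact smooth family of data, $u$ depends continuously on the datum in $C_tH^1$, and $\mu$ does so weakly in $L^2H^1$.

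\section{Preliminaries}\label{sec:prelim}

In this section time is frozen and $\mu=-\Delta u+F'(u)\in H^1$. The stress $T=e(u)I-\nabla u\otimes\nabla u$ satisfies $\div T=\mu\nabla u$, that is,
\begin{equation}\label{stress}
\int T:DX=\int u\div(\mu X)
\end{equation}
for compactly supported Lipschitz fields $X$. Fix $u_*>0$ such that $F''\ge b/2$ outside $[u_*,1-u_*]$, and write
\begin{gather*}
Z=\{u_*\le u\le1-u_*\},\qquad\Gamma=\{u=\tfrac12\},\\
\Theta(x,\rho)=\frac2{\pi\rho^2}\int_{B_\rho(x)}e(u),\qquad\|\mu\|_*=\|\nabla\mu\|_{L^2}+\|\mu\|_{L^6}.
\end{gather*}
A \emph{front} is a function $q(\nu\cdot(x_0-x))$ with $|\nu|=1$.

We use three standard interior estimates. If $\|\mu\|_{L^6}$ is small, the maximum principle shows that $u$ is uniformly close to $[0,1]$; hence $u$ is bounded in $C^{1,1/2}$ and the singularities of $F$ play no role. Next, with $Y=e^{-|x|/C}/|x|$, comparison gives
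\begin{equation}\label{tail}
\begin{aligned}
|u-\one_{u>1/2}|&\lesssim Y*|\mu|+e^{-\dist(\cdot,Z)/C},\\
|\nabla u|&\lesssim Y*|\nabla\mu|+e^{-\dist(\cdot,Z)/C},
\end{aligned}
\end{equation}
up to exponentially small boundary terms. By elliptic regularity $|\nabla u|$ is also bounded by weighted local $L^6$ norms of $\mu$ plus the exponential term, and $\int e\lesssim\int\mu^2$ far from $Z$. Finally, since $F''\ge-C$, the differentiated equation bounds $D^2u$ by $\nabla u$ and $\nabla\mu$, locally in $L^2$.

We also need two published theorems, both valid for the potentials in \textbf{H1}.
\begin{itemize}
\item (Tonegawa \cite{To}.) Let $u_k$ be uniformly bounded on $B_{\rho_k}$, with $\rho_k\to\infty$, $\Theta(0,\rho_k)\le C$ and $\rho_k^{1/2}\|\mu_k\|_*\to0$. Along a subsequence, the rescaled energy measures converge to $\frac12$ times the weight of a stationary integral varifold.
\item (Wang \cite{Wang}.) There is $\eta_*>0$ such that a bounded entire solution with $\mu=0$ and $\limsup_{\rho\to\infty}\Theta(0,\rho)\le1+\eta_*$ is $0$, $1$ or a front.
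\end{itemize}
We decrease $\eta_*$ so that, by Allard's theorem \cite{Al}, a stationary integral varifold in $\R^3$ with density at infinity at most $1+\eta_*$ is zero or a plane. We refer to these three facts as \emph{the blow-up alternative}.

\begin{lemma}\label{lem:dens}
There is $\eta_0>0$ such that, if $x\in Z$, $\rho\ge1/\eta_0$ and $\rho^{1/2}\|\mu\|_{*,B_\rho(x)}\le\eta_0$, then $\Theta(x,\rho)\ge\eta_0$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of counterexamples with $\eta_0\to0$. We have $\Theta(x,1)\ge c_0$ for some $c_0\in(0,\frac12)$. Let $\rho'\le\rho$ be the largest radius with $\Theta(x,\rho')\ge c_0$. Then $\rho/\rho'\to\infty$. The limit at scale $\rho'$ has nonzero energy and density at infinity at most $c_0$, against the blow-up alternative.
\end{proof}

The next result is a version of Wang's regularity theorem with a chemical potential.

\begin{proposition}\label{prop:flat}
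There are $\eta_1,C>0$ with the following property. Let $\rho\ge1/\eta_1$, $L=\log^2\rho$, $\rho^{1/2}\|\mu\|_{*,B_{2\rho}}\le\eta_1$, and $\Theta(x,\rho)\le1+\eta_1$ for all $x\in B_\rho$. Then, in $B_{\rho/2}$, the set $Z$ lies within distance $C$ of $\Gamma$, the normal $\nu=-\nabla u/|\nabla u|$ is defined on $\Gamma$, and for $x,y\in\Gamma$
\begin{gather}
\|u-q(\nu(x)\cdot(x-\cdot))\|_{C^1(B_{10L}(x))}\le L^C\rho^{-1/2},\label{fl1}\\
|\nu(x)-\nu(y)|\le\big(C|x-y|^{1/2}+L^C\big)\rho^{-1/2}.\label{fl2}
\end{gather}
\end{proposition}
\begin{proof}
\emph{Step 1.} Assume in addition, for a small $\theta>0$, that $\Gamma$ is a graph on which $\nu$ oscillates by at most $\theta$, that $Z$ is within distance $C$ of $\Gamma$, and that $u$ is $\theta$-close to a front in $C^1(B_{1/\theta}(y))$ for each $y\in\Gamma$. Let $\theta'$ denote quantities that vanish with $\theta$ and $\eta_1$. For $x\in\Gamma$ and $L\le l\le\rho/4$ set
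\[
X(l)=\min_{|n|=1}\int_{B_l(x)}|\nabla u-(n\cdot\nabla u)n|^2.
\]
By \eqref{tail}, $X(l)\le\theta'l^2$, and the optimal $n$ is $\theta'$-close to $\nu(x)$. Take $n=e_3$, write $\Gamma=\{x_3=f(x')\}$, and put $Q=q'(f(x')-x_3)$.

For $j=1,2$ we have $(-\Delta+F''(u))\partial_ju=\partial_j\mu$. We test with $\partial_ju$ times a squared cutoff. On vertical lines we use the spectral gap of $-\partial^2+F''(q)$, whose kernel is spanned by $q'$. On a cylinder of size $l/4$ this gives
\[
\nabla'u=a(x')Q+w,\qquad\int|w|^2\le\theta'X(l)+C_\theta/\rho.
\]
With a cutoff $\psi(x_3)$ at scale $l$, let
\[
U=\int\psi\int_0^u\sqrt{2F}\,dx_3,\qquad W=-\int\psi\,\partial_3u\,\nabla'u\,dx_3.
\]
On each line, $\sqrt{2F(u)}$ and $-\partial_3u$ are $\theta'$-close to $Q$ in $L^2$. So $\nabla U$ and $W$ both equal $a/2$ up to an error of squared $L^2$ norm $\theta'X(l)+C_\theta/\rho$. Moreover
\[
\div W=\int(\psi\mu\,\partial_3u+\psi'T_{33})\,dx_3 .
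\]
By \eqref{tail} and the $L^4$ trace inequality on the translates of $\Gamma$, this has $L^2$ norm at most $C(l/\rho)^{1/2}$. Thus $a$ is the gradient of a harmonic function, up to a squared error $\theta'X(l)+C_\theta l^3/\rho$. Tilting $n$ by the value of this gradient at the centre, we obtain
\[
X(\varkappa l)\le C(\varkappa^4+\theta')X(l)+C_\theta l^3/\rho\qquad(\varkappa<1/8).
\]
We fix $\varkappa$, then $\theta$, and iterate to get $X(l)\le Cl^3/\rho$. Hence the optimal directions at consecutive scales differ by $O((l/\rho)^{1/2})$.

At $l=100L$, the equation shows that $\nabla'u=O(L^C\rho^{-1/2})$ in $H^1$. On a typical vertical line, $-\partial_3^2u+F'(u)$ is therefore of this size in $L^2$. By the spectral gap, $u$ is this close to a translate of $q$ on the middle half of the line. Poincar\'e's inequality and the $W^{2,6}$ estimate give \eqref{fl1}, and \eqref{fl2} follows.

\emph{Step 2.} Take a sequence with $\eta_1\to0$. We show that the assumptions of Step 1 eventually hold on balls of radius comparable to $\rho$.

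First, $\Theta(x,l)\le1+o(1)$ for all $l\le\rho$. Otherwise fix a small $\eta'<\eta_*$ and consider the largest $l$ with $\Theta(x,l)=1+\eta'$. If $\rho/l$ is bounded, the limit varifold violates the monotonicity formula. If $\rho/l\to\infty$, the limit is a plane or a front, whose density ratios are at most one.

Consequently $u$ converges to a front around any sequence of points of $Z$. For $x\in\Gamma$, let $l(x)$ be the largest radius on which $\nu$ oscillates by at most $\theta$. Then $l(x)\to\infty$, and $\Gamma$ is a single graph near $x$ at that scale. Suppose that $l(x)/\dist(x,\partial B_{3\rho/4})$ is not bounded below, and rescale by $l(x)$ at a point where this ratio is minimal. By Step 1, the rescaled normals are asymptotically equicontinuous on bounded sets. The limit varifold is a plane of multiplicity one. So there is a single sheet, and it converges to the plane in $C^1$. This contradicts the maximality of $l(x)$.
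\end{proof}

\section{The droplet problem}\label{sec:drop}

\subsection{Initial data and a priori assumptions}
The parameters are chosen in the following order: $\delta$ small, $\eta$ small, $K$ large, $\alpha$ small, $R_0=R(t_0)$ large. The volume fraction will be $\phi=4\pi\alpha^3\langle V\rangle$.

Constants in $\lesssim$ depend only on $F$ and $\beta$, while those in $\lesssim_K$ may also depend on $\delta,\eta,K$. We write $\bar\eta$ for quantities that vanish with $\eta$; they are much smaller than $\delta^2$. We write $o(1)$ for quantities that vanish, for fixed $\delta$ and $\eta$, as $K,1/\alpha,R_0\to\infty$ in the stated order. Set $\kappa=10^{-3}$ and
\[
s=\log\frac R{R_0},\quad d=\frac R\alpha,\quad\lambda=R^{0.985},\quad\ell=KR,\quad\Lambda=\alpha^{-1/4}d,\quad\xi^2=\frac{d^3}{4\pi R}.
\]
Thus $\lambda\ll R\ll\ell\ll d\ll\Lambda\ll\xi$. Here $d$ is the distance between droplets, and $\xi\simeq R/\sqrt\phi$ is the screening length of \cite{NO}. We work on the torus of side $nd_0$, where $d_0=d(t_0)$, for $R\le\sqrt\phi\,nd_0$.

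Let $m_\Lambda\ge0$ be a radial mollifier. Let $\tilde m_\lambda$ be a radial mollifier with sufficiently many vanishing moments, and put $\mu^\lambda=\tilde m_\lambda*\mu$. The \emph{ambient potential} is $c=m_\Lambda*\mu$.

The \emph{sites} are the points $x_i=d_0z$ with $z\in\{1,\dots,n\}^3$. Let $n_0\simeq\alpha^{-1/8}$ be a power of two. Write $z=2^kz'$ with $z'\notin2\mathbb Z^3$, and let $j\in\{0,\dots,n_0-1\}$ be the residue of $\lfloor z_1'/2\rfloor$ modulo $n_0$. The \emph{label} $a_i$ is defined by
\[
e^{-3a_i}=8^{-k}\big(1-7j/(8n_0)\big).
\]
Sites with $a_i\ge s-\frac12$ are $d/4$-separated. By periodicity of each level $k$, as $\alpha\to0$,
\begin{equation}\label{equi}
d^3\sum_{a_i>s+\sigma}m_\Lambda(x-x_i)-e^{-3\max(\sigma,-s)}\to0,
\end{equation}
uniformly in $x$, $s$ and $\sigma\ge-\frac12$.

Given numbers $v_i^0$, put $r_i^0=\max\{R_0(3v_i^0)_+^{1/3},R_0^{1/2}\}$. Let $q_1$ be a bounded solution of $-q_1''+F''(q)q_1=1-2q'$; it exists since $\int q'^2=\frac12$. On $B(x_i,2r_i^0)$ we set
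\[
u(t_0)=(q+q_1/r_i^0)(r_i^0-|x-x_i|),
\]
with an exponentially small smoothing at $x_i$. Outside the balls $B(x_i,3r_i^0)$, $u(t_0)$ is the small constant at which $F'=1/R_0$. In between we interpolate with a fixed cutoff. Then $\int|\nabla\mu(t_0)|^2\lesssim1/r_i^0$ on each of these balls.

A \emph{cutoff} is a function $\zeta=\zeta_0(|x-x_0|/l)^N$ with $\ell/100\le l\le\ell$. Here $\zeta_0$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$, and $N$ is a large fixed integer. Let $\zeta_i$ be the cutoff with $x_0=x_i$ and $l=\ell$, and let $B_i=B(x_i,\ell)$. We define the radii through the energy:
\[
2\pi r_i^2=\int\zeta_i^2e(u).
\]
Site $i$ is \emph{alive} until the first time at which $r_i\le R^{2/3-\kappa}$. We put $v_i=r_i^3/(3R^3)$ while it is alive, and $v_i=0$ afterwards.

A \emph{window} is a time interval $I$ of length at most $\tau$, where $\tau\le\delta R^3$. On it we freeze $\lambda$, and we set
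\[
\cN^2=R^{1/5}\max(\tau,R^{9/4})^{14/15},\qquad\text{so that}\quad\tau\le\delta^{1/15}\cN^2,\quad\cN^2\ge R^{2.3}.
\]
We shall propagate three conditions.
\begin{description}
\item[B1] If $i$ is alive, there is $y_i\in B(x_i,R)$ with $\|u-\one_{B(y_i,r_i)}\|_{L^2(B_i)}^2\le\eta r_i^3$.
\item[B2] For all $x$, the energy in $B(x,R)\setminus\bigcup_{j\text{ alive}}B(x_j,10R)$ is at most $R^{4/3-\kappa}$.
\item[B3] For all $x$ and all windows, $\|\nabla\mu\|^2_{L^2(I\times B(x,R))}\le R^3$ and
\[
\|c(x,\cdot)-1/R\|_{L^2(I)}\le\delta^{1/4}\frac{\cN}R,\qquad\|\mu^\lambda-c(x,\cdot)\|^2_{L^2(I\times B(x,3\ell))}\le\delta^{-1/50}\ell\cN^2.
\]
\end{description}

\begin{proposition}\label{prop:drop}
Suppose that on $[t_0,t_*]$, for all $i$,
\begin{equation}\label{tube}
|v_i-V(a_i-s)|\le\delta^{1/2},\qquad\text{and}\quad s\le a_i+\delta^{1/2}\ \text{ if $i$ is alive}.
\end{equation}
Then \textbf{B1}--\textbf{B3} hold on $[t_0,t_*]$. On every $s$-interval $[s_1,s_2]$ of length at most one we have $\|Rc(x,\cdot)-1\|_{L^2(ds)}\lesssim\delta^{1/2}$, and, while $i$ is alive,
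\begin{equation}\label{ode}
v_i(s_2)-v_i(s_1)=\int_{s_1}^{s_2}\Big(\frac{r_i\,c(x_i,\cdot)-1}\beta-3v_i\Big)ds+o(1).
\end{equation}
\end{proposition}

The conditions hold strictly at $t_0$. By continuity, it suffices to assume them on an interval and to improve them there. We assume them for the rest of the section. Note that $r_i\le2R$ for alive sites.

\subsection{Uniform estimates}
Let $\zeta$ be a cutoff such that $\operatorname{supp}\nabla\zeta$ has distance at least $\ell/10$ from all alive sites. Write $c=c(x_0,t)$ and
\begin{gather*}
D=\int\zeta^2|\nabla\mu|^2,\qquad Q=\int\zeta^2\partial_tu,\\
H=\ell^{-2}\|\mu^\lambda-c\|^2_{L^2(B(x_0,3\ell))}+R^{-10}\big(1+\|\nabla\mu\|_{L^2(B(x_0,3\ell))}^2\big).
\end{gather*}

\begin{lemma}\label{lem:en}
We have
\begin{gather}
\|(\mu-c)\nabla\zeta\|_2^2+\ell^{-2}\|\zeta(\mu-c)\|_2^2\lesssim H+o(1)D,\label{po1}\\
\|\zeta\mu\|_2^2\lesssim_K\lambda^2D+R^2(H+Rc^2),\label{po2}\\
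\frac d{dt}\int\zeta^2e=-D+cQ+\mathcal R,\label{en}
\end{gather}
where $Q^2\lesssim\ell H+o(1)RD$ and $|\mathcal R|\le o(1)(D+KH+Rc^2+1/R)$. On windows,
\begin{equation}\label{force}
\int_IH=o(1)\frac{\cN^2}R,\qquad\int_I\big(|cQ|+|\mathcal R|+Rc^2\big)\lesssim\delta^{1/50}\frac{\cN^2}R+o(1)\int_ID.
\end{equation}
\end{lemma}
\begin{proof}
Put $l'=R^{1-\kappa/10}$. Where $\zeta_0\ge R^{-\kappa/10}$, we have $|\nabla^j\zeta|\lesssim\zeta/l'^j$ for $j=1,2$. Elsewhere $\zeta$ and these derivatives are $O(R^{-100})$, and the last term of $H$ absorbs their contribution. Poincar\'e's inequality therefore gives $\|\zeta(\mu-\mu^\lambda)\|_2\lesssim\lambda\sqrt D$, up to that term. This yields \eqref{po1}, \eqref{po2}, and the bound on $Q=\int(\mu-c)\Delta\zeta^2$. By Sobolev's inequality, also $\|\zeta(\mu-c)\|_6^2\lesssim D+H$.

Identity \eqref{en} holds with
\[
\mathcal R=-\int(\mu-c)\nabla\zeta^2\cdot\nabla\mu+\int\nabla\mu\cdot\nabla(\nabla u\cdot\nabla\zeta^2)+\int e\,\partial_t\zeta^2.
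\]
The first term is controlled by \eqref{po1} and Young's inequality, and the third by \textbf{B2}.

For the second, let $\mathcal E\ge R$ bound the energy in the $\ell/20$-neighbourhood of the annulus $\operatorname{supp}\nabla\zeta$. Cover the annulus by balls of radius $C\sqrt{\mathcal E}$, and call a ball dirty if its double meets $Z$. By Lemma~\ref{lem:dens}, $\|\mu\|_*^2\gtrsim\mathcal E^{-1/2}$ near each dirty ball. Applying this to the dirty ball on which $\zeta$ is largest, we get
\begin{equation}\label{dirty}
\sum_{\rm dirty}\int\zeta^2e\lesssim_K\mathcal E^{3/2}(D+H+Rc^2).
\end{equation}
On the other balls $\nabla u$ is controlled by $\nabla\mu$, by \eqref{tail}. With $\mathcal E\lesssim_KR^{4/3-\kappa}$, the integral of $\zeta^2(|\nabla u|^2+|D^2u|^2)$ over the annulus is thus $\lesssim_KR^{2-3\kappa/2}(D+H+Rc^2)$. Since $R^{2-3\kappa/2}\ll l'^2$, the bound on $\mathcal R$ follows. Finally, \eqref{force} follows from \textbf{B3}, since $\|c\|_{L^2(I)}\lesssim\delta^{1/30}\cN/R$.
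\end{proof}

Call a site \emph{recent} if it is alive or died less than $R^2$ units of time ago. Quantities associated with $\zeta_i$ carry the index $i$.

\begin{lemma}\label{lem:base}
\emph{(a)} If $i$ is recent but dead, then $\int\zeta_i^2e\lesssim R^{4/3-2\kappa}$. If $x$ has distance at least $\ell/2$ from all recent sites, the energy in $B(x,R)$ is at most $R^{1.31}$.

\emph{(b)} If $i$ is alive and $r/2\le r_i\le2r$ on a window $I$, then
\[
\int_ID_i+r\osc_Ir_i+r\min(r,\osc_Iy_i)\lesssim\frac{|I|}r+\delta^{1/50}\frac{\cN^2}R+\bar\eta r^2.
\]
\end{lemma}
\begin{proof}
(a) For $\tau=R^2$ we have $\cN^2/R=R^{1.3}$, so the first claim follows from \eqref{en}. For the second, use the cutoff at $x$ with $l=\ell/10$. By \eqref{en} and \textbf{B2}, the last $R^2$ units of time contain an instant at which $D\lesssim_KR^{-2/3-\kappa}$ and $H+Rc^2\lesssim R^{-0.7}$. At that instant $Z$ does not meet $B(x,\ell/20)$, by Lemma~\ref{lem:dens}. By \eqref{tail} and \eqref{po2}, the energy in $B(x,\ell/40)$ is then at most $R^{1.305}$. We restart \eqref{en} from that instant with $l=\ell/100$. If $t<t_0+R^2$, we start from $t_0$.

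(b) By \eqref{en}, $\int_ID_i\lesssim r\osc r_i+\delta^{1/50}\cN^2/R$. Testing $\partial_tu=\Delta\mu$ with bump functions at scale $r$, and using \textbf{B1}, gives
\[
r^2\big(\osc r_i+\min(r,\osc y_i)\big)\lesssim\Big(r|I|\int_ID_i\Big)^{1/2}+\bar\eta r^3.
\]
We conclude by Young's inequality.
\end{proof}

\subsection{Regularity in time}
Fix $i$ and a time $\bar t$ up to which $i$ is alive. Let $r=r_i(\bar t)$, move the origin to $y_i(\bar t)$, write $\omega=x/|x|$, and drop the index $i$. Set
\[
\tau_k=2^{-k-3}\delta r^3,\qquad I_k=[\bar t-\tau_k,\bar t\,]\cap[t_0,\infty),\qquad A_k=r^{-4/5}\tau_k^{14/15}.
\]
Call $k$ \emph{admissible} if $A_k\ge\frac12R^{1.3}$ and $\tau_kA_k\ge R^{3.31}$. The index $0$ is admissible, and the last admissible index has $A_k\lesssim R^{1.324}$. For admissible $k$, with $\rho_k=\tau_k^{1/3}$,
\begin{equation}\label{expo}
\tau_k\ge R^{1.986},\quad\rho_k\gtrsim r^{3/4},\quad\frac{\cN^2}R\lesssim A_k,\quad\epsilon_k:=\frac{A_k}{\rho_k^2}=\Big(\frac{\rho_k}r\Big)^{4/5}\le\delta^{4/15}.
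\end{equation}

We attach a set to each time. Let $\mathsf a=r^{-2/5}$ and $\mathcal T=\{\mathsf a<u<1-\mathsf a\}\cap B_i$. Let $E\subset B_i$ minimize the perimeter in $B_i$ among the sets between $\{u\ge1-\mathsf a\}$ and $\{u>\mathsf a\}$. Put
\[
\df=\int\zeta^2e-\tfrac12\Per(E;B_i)+Cr^{6/5}.
\]
Since $e\ge\sqrt{2F(u)}|\nabla u|$, the coarea formula gives $\df\ge0$ for large $C$. Applied on dyadic ranges of values near the wells, it also gives
\begin{equation}\label{trans}
|\mathcal T|\lesssim r^2\log r+r^{4/5}\df,\qquad\int_{B_i\setminus\mathcal T}|u-\one_E|^2\lesssim\df.
\end{equation}
Let $U$ be a ball in $B_i$, or the complement of one. Compare $E$ with the set that equals $E$ in $U$ and a superlevel set of $u$ outside. For almost every radius we obtain
\begin{equation}\label{loc}
\int_U\zeta^2e\le\tfrac12\Per(E;\overline U\cap B_i)+\df+\mathcal H^2(\partial U\cap\mathcal T).
\end{equation}
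Let $\varpi$ be a radial cutoff, equal to $1$ for $\frac34\le|x|/r\le\frac54$ and supported in $\frac12<|x|/r<\frac32$. For a unit vector field $n(\omega)$ set
\[
\Rel(E|n)=\int_{B_i\cap\partial^*E}(1-\varpi\,n\cdot\nu_E).
\]
Below, $\theta$ denotes quantities bounded by a constant times a positive power of $\delta$.

\begin{proposition}\label{prop:camp}
There is $C_1$ such that, for every admissible $k$:
\begin{itemize}
\item[(a)] $\int_{I_k}D\le A_k$;
\item[(b)] $\df+\Rel(E|n_k)\le C_1A_k$ at all times in $I_k$, for a unit field $n_k$ with
\[
|n_k-\omega|\le\theta,\qquad|n_k(\omega)-n_k(\omega')|\lesssim(r|\omega-\omega'|/\rho_k)^{1/2}+\rho_k^{-1/3}.
\]
\end{itemize}
Moreover, at time $\bar t$ the energy in $B_i\setminus B_{(1+\bar\eta)r}$ is $\lesssim R^{1.324}$.
\end{proposition}
\begin{proof}
For $k=0$, Lemma~\ref{lem:base}(b) gives (a). It also shows that the centre and the radius move by $O(\delta^{14/15}r)$ on $I_0$. With $n_0=\omega$, the divergence theorem and \textbf{B1} give $2\df+\Rel\lesssim(\delta^{28/15}+\bar\eta)r^2$, which is (b). Assume (a) and (b) for an admissible $k$, and drop the index $k$.

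\emph{Step 1: Lipschitz approximation.} At each time in $I$ there is a set $E'=\{|x|<f'(\omega)\}$, with $f'$ $Cr$-Lipschitz and $|f'-r|\le r/4$, such that
\begin{equation}\label{lip}
\mathcal H^2\big(B_i\cap(\partial^*E\,\triangle\,\partial E')\big)\lesssim A,\qquad|E\triangle E'|\lesssim A^{3/2}.
\end{equation}
Indeed, by (b), the part of $\partial^*E$ where $\varpi=0$ or $|\nu_E-\omega|\ge\frac1{10}$ has area $\lesssim A$. This part contains all inward crossings of rays. On a ray, outward crossings exceed inward ones by at most one. So $f_E=\frac r2+\int_{r/2}^{3r/2}\one_E\,d|x|$ satisfies $|Df_E|\le Cr\,d\omega+\mathfrak m$, where $\mathfrak m$ has mass $\lesssim A/r$. We discard the directions in which the maximal function of $\mathfrak m$ exceeds $r$, or in which there are several crossings. They have measure $\lesssim A/r^2$. On the remaining directions $f_E$ is $Cr$-Lipschitz, and we let $f'$ be an extension. It is close to $r$ in $L^1$, hence uniformly. The area formula and the isoperimetric inequality give \eqref{lip}.

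\emph{Step 2: good times are flat.} Put
\[
J=H+Rc^2+R^{1/200}\tau^{-1}\big(\|\zeta\mu\|_2^2+R^3c^2\big),\qquad G=D+J.
\]
By \eqref{po2}, \eqref{force} and admissibility, $\int_IJ\le\theta A$. Here we use $\lambda^2=R^{1.97}$ and $R\cN^2\lesssim R^{-1/100}\tau A$. Call $t\in I$ \emph{good} if $G(t)\le8A/\tau$. At a good time, $\rho\|\mu\|_*^2\lesssim\epsilon$ on balls of radius $2\rho$ in $\{\zeta\ge\frac12\}$, and $\|\zeta\mu\|_2^2=o(A)$.

By \eqref{trans}, $|\mathcal T|\lesssim r^2\log r+\rho^{14/5}=o(\rho^3)$. Hence \eqref{loc}, \eqref{lip} and (b) give $\Theta(x,\rho)\le1+\theta$ near $\partial E'$. Together with Lemma~\ref{lem:dens}, they also show that $Z\cap B_i$ lies within $O(\rho)$ of $\partial E'$. So Proposition~\ref{prop:flat} applies along $\Gamma$. By \eqref{tail} and $\sqrt G\ll\mathsf a$, the set $\mathcal T$ lies in the layer of width $L=\log^2\rho$ around $\Gamma$.

Test $\nabla\one_E$ with a bump function of radius $l$ centred at $x\in\Gamma$. We compare the result with $n$ by (b), and with $\nu(x)$ by \eqref{fl2}. This gives
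\[
|\nu(x)-n(x/|x|)|\lesssim\sqrt A/l+(l/\rho)^{1/2}\lesssim\epsilon^{1/6}\qquad\text{for }l=\rho\epsilon^{1/3}.
\]
Since $\sum_k\epsilon_k^{1/6}\le\theta$, the normals stay $\theta$-close to $\omega$ throughout the induction. In particular, $\Gamma\cap B_i$ is a single radial graph.

Let $\Xi(u)$ be the primitive of $\sqrt{2F}\,\one_{(\mathsf a,1-\mathsf a)}$, normalized to run from $0$ to $1$. Define $S=\{|x|<f(\omega)\}$ by $f^2/2=\int_0^{2r}\Xi(u)|x|\,d|x|$. By \eqref{fl1}, the normal $n'$ of $S$ is within $L^C\rho^{-1/2}$ of $\nu$. In the layer, therefore, $e=-\frac12n'\cdot\nabla\Xi(u)+O(\mathsf a^2+L^C/\rho)$. Integration along rays gives $-\int n'\cdot\nabla\Xi(u)=\Per(S)$. Outside the layer the weighted energy is $o(A)$, by \eqref{tail} and by \eqref{dirty} with $\mathcal E\lesssim_KR^{1.31}$. Since $r^2/\rho\lesssim r^{5/4}$,
\begin{equation}\label{F1}
\int\zeta^2e=\tfrac12\Per(S)+o(A).
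\end{equation}
Next let $X=\varpi g(\omega)\omega$, where $|g|\lesssim\rho$ and $|\nabla g|\lesssim1$. Here, and in Step 3, gradients and norms of $g$ are taken on $\partial S$. Then \eqref{stress} gives
\begin{equation}\label{F2}
\Big|\frac12\int_{\partial S}\div_{\partial S}X-\int_{\partial S}\mu X\cdot n'\Big|\le o(1)\big(A+\|\nabla g\|_2^2+\rho^{-2}\|g\|_2^2\big).
\end{equation}
Indeed, by \eqref{fl1}, the layer contributes to the left side of \eqref{stress} an error $L^Cr\rho^{-1/2}(\|\nabla g\|_2+\|g\|_2/r)$. To the right side it contributes $\sqrt G\,(\sqrt L\|g\|_2+(r^2L)^{5/6})$. The errors outside the layer are $o(A)$, by \eqref{tail}.

\emph{Step 3: convexity.} Let $t_1\in I$ be good and $t_2\in[t_1,\bar t\,]$. The objects $S,f,n',\mu,c,D,J,G$ refer to $t_1$, and $E,E',f',\df$ refer to $t_2$. Put
\[
\hat\mu=\chi_\ell(\mu-c)+\chi_rc.
\]
Here $\chi_\ell$ and $\chi_r$ are cutoffs at the scales $\ell$ and $r$, supported in $B_i$ and equal to $1$ on $B_{3r}$. By \eqref{po1},
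\begin{equation}\label{hat}
\|\nabla\hat\mu\|_2\le(1+o(1))\sqrt D+C\sqrt J,\qquad\|\hat\mu\|_2^2=o(A).
\end{equation}
We claim that
\begin{equation}\label{conv}
\Big[\int\zeta^2e\Big]_{t_1}^{t_2}\ge\int\hat\mu\,(u(t_2)-u(t_1))+\df+\tfrac14\Rel(E|n')-\theta A.
\end{equation}

Let $g=(f'^2-f^2)/(2f)$. The flux of $n'$ through a radial graph is linear in the square of its radius function. Hence
\[
\int_{\partial E'}n'\cdot\nu_{E'}=\Per(S)+\int_{\partial S}\div_{\partial S}X.
\]
Write $\varpi n'=\varpi\omega+O(\theta)$, and use the divergence theorem and \eqref{lip}. The fluxes through $\partial E'$ and $\partial^*E$ then differ by at most $\theta A$. Thus
\begin{equation}\label{cal}
\Per(E;B_i)\ge\Per(S)+\int_{\partial S}\div_{\partial S}X+\Rel(E|n')-\theta A.
\end{equation}

By \eqref{trans}, \eqref{lip} and \eqref{expo},
\begin{equation}\label{dec}
u(t_2)-u(t_1)=\one_{E'}-\one_S+w_1+w_2\quad\text{in }B_i,
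\end{equation}
where $\|w_1\|_{6/5}\le\theta\sqrt{\tau A}$ and $\|w_2\|_2^2\lesssim A$. By the equation and (a), it follows that
\[
\Big|\int\psi(\one_{E'}-\one_S)\Big|\lesssim\sqrt{\tau A}\,\|\nabla\psi\|_2
\]
whenever $\psi$ is supported within $O(\rho)$ of $\partial S$. A bump function inside $E'\triangle S$ gives $\|g\|_\infty\lesssim\epsilon^{1/5}\rho$. The function $g$, cut off at distance $\rho$ from $\partial S$, gives $\|g\|_2^2\lesssim\rho^2(A+\|\nabla g\|_2^2)$. By \eqref{lip} we also have $\|\nabla g\|_2^2\lesssim\Rel(E|n')+A+r^{-2}\|g\|_2^2$. Therefore
\[
\|\nabla g\|_2^2+\rho^{-2}\|g\|_2^2\lesssim A+\Rel(E|n').
\]
The Cauchy-Schwarz inequality along rays and the trace inequality now give
\[
\Big|\int\mu(\one_{E'}-\one_S)-\int_{\partial S}\mu X\cdot n'\Big|\lesssim(G\|g\|_\infty)^{1/2}\|g\|_2\le\theta\big(A+\Rel(E|n')\big).
\]
Finally, $|\int\hat\mu(w_1+w_2)|\le\theta A$. Combining these bounds with \eqref{F1}, \eqref{F2} and \eqref{cal} proves \eqref{conv}.

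\emph{Step 4: iteration.} By \eqref{en}, \eqref{force} and $\partial_tu=\Delta\mu$, inequality \eqref{conv} becomes
\begin{equation}\label{key}
\int_{t_1}^{t_2}D+\df+\tfrac14\Rel(E|n')\le\|\nabla\hat\mu\|_2\int_{t_1}^{t_2}\sqrt D+\theta A.
\end{equation}
If $t_0\in I$, we take $t_1=t_0$. Since $G(t_0)\le\theta A/\tau$, both (a) and (b) follow for $k+1$.

Otherwise the first half of $I$ contains a good time. Then \eqref{key} gives (b) for $k+1$, with $n_{k+1}=n'$. The resulting constant does not depend on $C_1$, which enters only through $\theta$. This fixes $C_1$.

To prove (a), let $Y(h)=\int_{\bar t-h}^{\bar t}D$. If $\bar t-h$ is good, then \eqref{hat} and \eqref{key} give
\[
Y(h)\le h\,Y'(h)+Ch\sqrt{JG}\,(\bar t-h)+\theta A.
\]
If it is not good and $h\ge\tau/2$, the same inequality holds because $h(D+J)\ge4A$. Integrating $(Y/h)'$ over $[\tau/2,\tau]$ yields
\[
Y(\tau/2)\le(\tfrac12+\theta)A\le2^{-14/15}A=A_{k+1}.
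\]
This completes the induction.

At the last admissible index and at time $\bar t$, \textbf{B1} and the Lipschitz bound give $E'\subset B_{(1+\bar\eta)r}$. The final assertion follows from \eqref{loc}, \eqref{trans} and \eqref{lip}, after enlarging $\bar\eta$.
\end{proof}

Proposition~\ref{prop:camp} and Lemma~\ref{lem:base}(a) improve \textbf{B2}. They also give, for windows with $\tau\ge R^{9/4}$,
\begin{equation}\label{mor}
\int_{I\cap\{i\text{ alive}\}}r_iD_i\lesssim\cN^2,\qquad\int_I\int_{B(x,R)}\big(|\nabla\mu|^2+R^{-2}\mu^2\big)\lesssim_K\tau^{2/3}.
\end{equation}
To see this, let $r$ be the maximum of $r_i$ on $I$. If $\tau\le\delta r^3/16$, we use Proposition~\ref{prop:camp}(a). Otherwise we multiply \eqref{en} by $r_i$, and bound $\osc r_i^3\lesssim\cN^2$ by Lemma~\ref{lem:base}(b). In this second case \eqref{en} also gives $\int D_i\lesssim r^2+\cN^2/R\lesssim_K\tau^{2/3}$. Away from alive sites we use \eqref{en} and \textbf{B2}. In particular, the first bound in \textbf{B3} is improved.

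\subsection{Screening}
The next lemma improves the remaining bounds in \textbf{B3}. Its proof uses capacitary test functions, as in \cite{CM}.

\begin{lemma}\label{lem:scr}
For windows with $\tau\ge R^{9/4}$, all $x$, and $0\le h\le\Lambda^2$,
\begin{gather}
\|\mu^\lambda-c(x,\cdot)\|^2_{L^2(I\times B(x,3\ell))}\lesssim\ell\cN^2,\label{S1}\\
\|c(x,\cdot)-c(x,\cdot-h)\|_{L^2(I\cap[t_0+h,\infty))}\lesssim_K\alpha^{1/4}\cN/R,\label{S2}\\
\|c(x,\cdot)-1/R\|_{L^2(I)}\lesssim\big(\delta^{1/2}\sqrt\tau+\delta^{3/4}\cN\big)/R.\label{S3}
\end{gather}
\end{lemma}
\begin{proof}
We extend $I$ backwards by $R^{9/4}$, stopping at $t_0$ if necessary, and we freeze $R$ and $\xi$.

\emph{Step 1: the sources.} By Lemma~\ref{lem:base}(b), for each alive $j$ there are $\tilde y_j(t)$ and $\tilde r_j(t)$ with the following properties. They are within $\bar\eta r_j$ of $y_j$ and $r_j$, and their speeds are at most $C_\eta r_j^{-2}$. The ball $B(\tilde y_j,\tilde r_j)$ contains the ball of Proposition~\ref{prop:camp}, with a margin $\bar\eta r_j$. Let $\psi_j$ be the capacitary potential of this ball in the concentric ball of radius $\tilde r_j/\eta$. We set $\psi_j=0$ after death. Then
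\begin{equation}\label{heat}
(b^{-1}\partial_t-\Delta)\mu=-\sum_j(f_j+\div g_j-\partial_th_j)-\partial_tw,
\end{equation}
where
\begin{gather*}
f_j=u\,\partial_t\psi_j-\nabla\psi_j\cdot\nabla\mu,\qquad g_j=\psi_j\nabla\mu,\qquad h_j=\psi_j\mu/b,\\
w=\Big(1-\sum\psi_j\Big)(u-\mu/b).
\end{gather*}
Put $M_j=1+\sqrt{r_j(D_j+H_j)}+r_j|c(x_j,\cdot)|$. By \eqref{mor}, $\|M_j\|_{L^2(I)}\lesssim\cN$. Before death, Proposition~\ref{prop:camp} and the isoperimetric inequality give $\|u\,\partial_t\psi_j\|_1=o(1)$. Hence
\[
\|f_j\|_1\lesssim M_j,\qquad r_j\|g_j\|_2+\|h_j\|_2\le C_\eta\sqrt R\,M_j.
\]
Take $X=x-y_j$ in \eqref{stress}, cut off outside $B(y_j,2r_j)$. By \textbf{B1} and the definition of $r_j$, the energy is within $\bar\eta r_j^2$ of the Modica-Mortola lower bound. It is therefore equipartitioned up to such an error, and the left side is $4\pi r_j^2(1+O(\bar\eta))$. It follows that the mean of $\mu$ on $\partial B(\tilde y_j,\tilde r_j)$ is $(1+O(\bar\eta M_j))/r_j$. By the $L^6$ bound, its mean on the outer sphere is $c(x_j,\cdot)+O(\bar\eta M_j/r_j)$. Thus
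\begin{equation}\label{flux}
\int f_j=4\pi\big(r_jc(x_j,\cdot)-1\big)+O(\bar\eta M_j).
\end{equation}

\emph{Step 2: negligible terms.} We have $b(u-\mu/b)=bu-F'(u)+\Delta u$. Consider a ball of radius $R$, and let $G'=\int(|\nabla\mu|^2+R^{-2}\mu^2)$ over a fixed dilate of it. On the support of $1-\sum\psi_j$ the energy is at most $R^{4/3}$. Where $|u|\le u_*$ we have $|bu-F'(u)|\lesssim F(u)$. The set where $|u|>u_*$ has measure $\lesssim R^2$. This follows from the isoperimetric inequality, the majority phase being $0$ by continuity in time. By Lemma~\ref{lem:dens}, this set is empty unless $G'\gtrsim R^{-2/3}$; near a droplet we apply that lemma with radius $CR^{0.662}\ll\bar\eta r_j$. On this set we use $\|F'(u)\|_2\lesssim R(1+\sqrt{G'})$. Altogether,
\begin{equation}\label{wout}
w=w_1+\div w_2,\qquad\|w_1\|_1\lesssim_KR^{4/3}+R^{7/3}\sqrt{G'},\qquad\|w_2\|_2\lesssim R^{2/3}
\end{equation}
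on the ball. By \eqref{mor}, $\|\tilde m_\lambda*w\|^2_{L^2(I\times B_R)}\le R^{0.95}\cN^2$.

Let $U=\mu^\lambda-1/R$. We mollify \eqref{heat}, add $\xi^{-2}U$ to both sides, and use the fundamental solution $\mathcal G$ of $b^{-1}\partial_t-\Delta+\xi^{-2}$. It satisfies $\iint\mathcal G=\xi^2$ and
\begin{equation}\label{ker}
\int_0^\infty\sup_{|x|\ge l}|\nabla^k\partial_t^m\mathcal G|\,dt\lesssim l^{-1-k-2m}e^{-l/(C\xi)}.
\end{equation}
Convolution with $\partial_t\mathcal G$ is bounded on $L^2$ in space-time. So $w$ contributes to $U$ an amount smaller, by a power of $R$, than the bounds to be proved. The initial datum and the jumps of the $\psi_j$ act as instantaneous sources, of mass $\lesssim_KR^2$ per ball of radius $R$. Each contributes $\lesssim_KR^4/\lambda\ll R\cN^2$ to the squared $L^2$ norm, and is negligible too. The past of the extended window is damped exponentially. Finally, the vanishing moments of $\tilde m_\lambda$ allow us to identify $c-1/R$ with $m_\Lambda*U$.

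\emph{Step 3: proof of \eqref{S1} and \eqref{S2}.} We use Young's inequality in time. By \eqref{ker}, the droplets outside $B(x,10\Lambda)$ produce a field whose oscillation over $B(x,3\Lambda)$, and under time shifts up to $\Lambda^2$, has $L^2(I)$ norm
\[
\lesssim_K\Lambda\xi d^{-3}\cN\simeq\alpha^{1/4}\cN/R.
\]
By \textbf{B3}, the same holds for the source $\xi^{-2}U$. At a given point, the droplets in $B(x,10\Lambda)$ other than the nearest contribute $\lesssim_K\Lambda^2d^{-3}\cN=\alpha^{1/2}\cN/R$. The nearest one contributes no more than this to averages at scale $\Lambda$. This proves \eqref{S2}. It also proves the same bound for $c(x,\cdot)-c(x',\cdot)$ when $|x-x'|\le2\Lambda$.

On $B(x,3\ell)$, the nearest droplet is estimated by
\begin{align*}
\|\mathcal G(t)*f_j\|_{L^2}&\lesssim\min(t^{-3/4},\ell^{3/2}t^{-3/2})\|f_j\|_1,\\
\|\nabla\mathcal G(t)*g_j\|_{L^2}&\lesssim\min\big(t^{-1/2},(r_j/\eta)^{3/2}t^{-5/4}\big)\|g_j\|_2,
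\end{align*}
and by the $L^2$ bound for $\partial_t\mathcal G$. The total is $\lesssim(\sqrt\ell+C_\eta\sqrt R)\cN$. This proves \eqref{S1}.

\emph{Step 4: proof of \eqref{S3}.} By \eqref{equi}, \eqref{tube} and $\langle P\rangle=1$, the sums over alive sites $d^3\sum m_\Lambda(x-x_j)$ and $d^3\sum m_\Lambda(x-x_j)r_j/R$ both equal $1+O(\delta^{1/2})$. By \eqref{flux}, Step 3 and the definition of $\xi$, the leading terms cancel, and
\[
\Big\|m_\Lambda*\Big(\xi^{-2}U-\sum f_j\Big)(x)\Big\|_{L^2(I)}\lesssim d^{-3}\big(\delta^{1/2}(\sqrt\tau+\delta^{1/4}\cN)+\bar\eta\cN\big).
\]
Convolution with $\mathcal G$ multiplies this bound by $\xi^2$. The terms $g_j$ and $h_j$ contribute $o(1)\cN/R$, by \eqref{ker}.
\end{proof}

Summing \eqref{S3} over $O(1/\delta)$ windows gives the bound on $Rc-1$ in Proposition~\ref{prop:drop}.

\subsection{Passage to the limit at one droplet}

\begin{lemma}\label{lem:round}
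Let $i$ be alive on $[t',\bar t\,]$, with $\int_{t'}^{\bar t}r_i^{-3}dt\le1$. Then there is a point $y$ such that, on this interval, $\|u-\one_{B(y,r_i)}\|^2_{L^2(B_i)}=o(r_i^3)$ and
\[
\tfrac13\big(r_i^3(t)-r_i^3(t')\big)=\int_{t'}^t\big(r_ic(x_i,\cdot)-1\big)+o(r_i^3).
\]
\end{lemma}
\begin{proof}
Fix $\delta$ and $\eta$, and take a sequence along which all our $o(1)$ terms vanish. We omit its index. Rescale space by $r_i(\bar t)$, time by $r_i(\bar t)^3$, and $\mu$ by $1/r_i(\bar t)$. Go back from $\bar t$ until $\int r_i^{-3}dt$ reaches a large number $N_1$, or until $t_0$. By Lemma~\ref{lem:base}(b), the radii stay bounded above and below on this interval.

\emph{Step 1: the limit sets.} By Proposition~\ref{prop:camp}(a), along a subsequence the energies converge uniformly, and $u\to\one_{S(t)}$ in $L^2$, uniformly in time. We pass to the limit in Proposition~\ref{prop:camp}(b) for fixed $k$, and then let $k\to\infty$. We find that the limit energy is $\frac12\Per(S(t))$. We also find that $S(t)=\{|x|<f\}$ is a radial graph of slope at most $\theta$, with $f$ continuous in time into $H^1(\mathbb S^2)$. We centre this graph at the barycentre. Define $r$ by $|S|=\frac43\pi r^3$, and set
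\begin{gather*}
\Pi=\Per(S)-4\pi r^2,\qquad\psi=\min(1,f/|x|),\\
\gamma=1/r-c,\qquad W=\zeta(\mu-c)-\gamma\psi,\qquad Y=\int\nabla\psi\cdot\nabla W.
\end{gather*}
Only $\gamma$, $W$ and $Y$ depend on the index.

\emph{Step 2: the evolution of $\Pi$.} On short time intervals, $\psi$ is uniformly close in $\dot H^1$ to a fixed test function $\psi_0$ that equals $1$ near $S$. Hence
\[
Q':=-\int\nabla(\zeta(\mu-c))\cdot\nabla\psi=-\gamma\|\nabla\psi\|_2^2-Y
\]
converges weakly to $4\pi r^2\dot r$.

We claim that $c(Q-Q')\to0$ in distributions. If $r_i/R\to0$, this follows from \eqref{force}. Otherwise $Q-Q'$ is bounded in $L^2$, and by \eqref{S2} we may mollify $c$ in time at the original scale $\Lambda^2$. We replace $\psi$ by $\psi_0$ and integrate $c\int(\zeta^2-\psi_0)\partial_tu$ by parts in time. In the original variables, \eqref{wout} and \textbf{B3} show that $\int(\zeta^2-\psi_0)u$ is $\lesssim_KR^2$ in quadratic mean, while $\dot c$ is $\lesssim_K1/(R\Lambda^2)$. The result is $\lesssim_KR^4/\Lambda^2=o(R^2)$, which proves the claim.

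Now \eqref{en} gives, in distributions,
\begin{equation}\label{Pi}
\tfrac12\dot\Pi=\lim\big(-\|\nabla W\|_2^2-\gamma Y\big),\qquad4\pi r^2\dot r=\lim\big(-\gamma\|\nabla\psi\|_2^2-Y\big).
\end{equation}
Since the energies converge, so do the stresses \cite{LM}. So \eqref{stress} yields the weak Gibbs-Thomson law $\int_{\partial S}\mu X\cdot\nu=\frac12\int_{\partial S}\div_{\partial S}X$, up to errors that vanish in $L^2$ in time. By approximation in $H^1(\mathbb S^2)$, this holds for the Lipschitz radial fields used below. We omit these errors.

\emph{Step 3: decay of $\Pi$.} At a given time, normalize $r=1$. Write $f=1+h$, $\mathcal D=\int_{\mathbb S^2}|\nabla h|^2$, and let $w=\mu-1$ be the trace of $W$ on $\partial S$. The harmonics of $h$ of degree $0$ and $1$ are of second order. Up to factors $1+O(\theta)$ we therefore have
\[
\Pi=\tfrac12\mathcal D-\|h\|_2^2,\qquad\mathcal D\le3\Pi,\qquad\|h\|_2^2\le\tfrac12\Pi.
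\]
The radial variations $f$, $h$ and $1/f$ give
\[
\int_{\mathbb S^2}wf^3=\Pi,\qquad\int_{\mathbb S^2}wf^2h=\Pi+O(\theta\Pi),\qquad\int_{\mathbb S^2}wf=-\Pi+O(\theta\Pi).
\]
A harmonic of degree $l$ and norm one has Dirichlet energy $l$ in the unit ball. The first two identities thus imply
\[
(1-\theta)\Pi\le\|\nabla W\|_{L^2(S)}\|h\|_2/\sqrt2,\qquad\text{so}\quad\|\nabla W\|^2_{L^2(S)}\ge(4-\theta)\Pi.
\]
The radial part of $Y$ is $\int_{\mathbb S^2}wf$, so
\[
|Y+\Pi|\le(1+\theta)\sqrt{\mathcal D}\,\|\nabla W\|_{L^2(S^c)}+\theta\Pi.
\]
We insert these bounds in \eqref{Pi} and use Young's inequality. The derivative of $\Pi/(2r^2)$ is then at most the limit of
\[
\big(-4+\tfrac34\gamma^2+2|\gamma|+\theta(1+\gamma^2)\big)\Pi\le\big(-1+C(c-1/R)^2\big)\Pi,
\]
where we used $|1-r/R|\le1$. By \eqref{S3}, $(c-1/R)^2$ has integral $O(\delta)$ per unit of $\int r^{-3}dt$. So $\Pi/r^2$ decays exponentially in this time variable. It vanishes at $t_0$.

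Letting $N_1\to\infty$, we get $\Pi=0$ on the last unit interval. There $S$ is a ball, and \eqref{Pi} shows that $\nabla W\to0$ in $L^2$. Thus the limit potential is radial, the centre does not move, and $r^2\dot r=\lim(rc-1)$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:drop}]
Summing Lemma~\ref{lem:round} over consecutive intervals gives \eqref{ode}. Once $r_i\ll R$, the same lemma and \textbf{B3} show that $r_i$ decreases geometrically from one interval to the next. Together with \eqref{tube}, this gives $\int r_i^{-2}dt\le C_\delta R$. So the total displacement of the centre is $o(R)$, and \textbf{B1} is improved as well.
\end{proof}

\section{The long-time asymptotics}\label{sec:long}

It remains to choose the numbers $v_i^0$ so that \eqref{tube} persists. Let $\bar u$ be the mean of $u$, and let $\varsigma\in[-\delta/10,\delta/10]$ be one more unknown. Define $\Phi$ by
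\[
\Delta\Phi=u-\bar u,\qquad\partial_t\Phi=\mu-1/R,\qquad\fint\Phi(t_0)=\varsigma R_0^2,
\]
and put $\Psi=R^{-2}m_\Lambda*\Phi$. Note that $\Lambda\partial_\Lambda m_\Lambda$ is the Laplacian of a function of size $1/\Lambda$ supported in $B_\Lambda$. Under \eqref{tube}, conditions \textbf{B1} and \textbf{B2} therefore give
\begin{gather}
\partial_s\Psi+2\Psi=(Rc-1)/\beta+o(1),\label{Psi1}\\
\xi^2\Delta\Psi=d^3\sum_im_\Lambda(\cdot-x_i)v_i-\langle V\rangle-\bar m+O(\bar\eta),\qquad\bar m=\frac{\bar u-\phi}{4\pi\alpha^3}.\label{Psi2}
\end{gather}

\subsection{The linear response}
Linearize \eqref{ode} around $V(a-s)$ and use \eqref{Psi1}. With $\sigma=a-s$, the deviation $X$ solves
\begin{equation}\label{lin}
\frac{dX}{ds}=p(\sigma)X+P(\sigma)(\partial_s\Psi+2\Psi).
\end{equation}
Let $p_1=(p+2)P+P'$. For any kernel $k$, a solution of \eqref{lin} is
\begin{multline}\label{X}
X[\Psi](s,\sigma)=P(\sigma)\Psi(s)+V'(\sigma)\int_0^\infty k(\sigma')\Psi(s+\sigma+\sigma')\,d\sigma'\\
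-\int_0^\sigma\frac{V'(\sigma)}{V'(\sigma')}p_1(\sigma')\Psi(s+\sigma-\sigma')\,d\sigma'.
\end{multline}
The term containing $k$ is a shift of the extinction time. We choose it so that the local mass responds to $\Psi$ with a definite sign.

\begin{lemma}\label{lem:k}
There are $k\in C_c^\infty(0,\infty)$ and $M_0$, depending only on $\beta$, such that for all bounded $\Psi$
\[
|X[\Psi]|\le M_0\sup|\Psi|,\qquad|\langle X[\Psi](s,\cdot)\rangle-\Psi(s)|\le\tfrac1{100}\sup|\Psi|.
\]
\end{lemma}
\begin{proof}
The first bound holds because $V'(\sigma)/V'(\sigma')$ decays exponentially in $\sigma-\sigma'$, and $p_1$ is locally integrable and bounded at infinity. Write $k\star\Psi=\int_0^\infty k(\sigma)\Psi(\cdot+\sigma)d\sigma$. Since $\langle P\rangle=1$,
\[
\langle X\rangle=\Psi+k_0\star(k\star\Psi)-k_1\star\Psi,\qquad k_0=3V'e^{-3\sigma},\quad k_1\in L^1.
\]
Moreover,
\[
(3-\partial_s)(k_0\star g)=3V'(0)g+(3V''e^{-3\sigma})\star g.
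\]
As $\int|V''|e^{-3\sigma}<V'(0)$, the right side can be inverted by a Neumann series. So for every $k_2\in C_c^\infty(0,\infty)$ there is $k\in L^1$ with $k_0\star(k\star\Psi)=k_2\star\Psi$. We take $k_2$ close to $k_1$ in $L^1$, and then approximate $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}
Let $\bar s$ be the final value of $s$. We define a continuous map on the box
\[
|v_i^0-V(a_i)|\le2M_0\delta,\qquad|\varsigma|\le\delta/10.
\]
Given a point of the box, solve \eqref{CH} and put
\[
\tilde\Psi(s)=\frac{\Psi(s)}{\max\{1,\ \|\Psi(s)\|_\infty/\delta,\ \xi\|\nabla\Psi(s)\|_\infty\}}\quad\text{for }s\le\bar s,
\]
and $\tilde\Psi=0$ for $s>\bar s$. For $0\le s\le\bar s_i:=\min(a_i-\delta^{2/3},\bar s)$, let
\[
z_i(s)=\frac{r_i^3}{3R^3}-V(a_i-s)-X[\tilde\Psi(x_i,\cdot)](s,a_i-s).
\]
At $s=0$ we use $v_i^0$ in place of the first term; this changes it by $o(1)$. Let $s_j=\min(j,\bar s_i)$ and $W_j=V'(a_i-s_j)$. For $s_j<\bar s_i$, define the defects
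\[
e_j=z_i(s_{j+1})-\frac{W_{j+1}}{W_j}z_i(s_j),
\]
and let $[e_j]$ be their truncation to $[-\delta^{7/6},\delta^{7/6}]$. The map sends
\[
v_i^0\mapsto V(a_i)+X[\tilde\Psi(x_i,\cdot)](0,a_i)-\sum_j\frac{W_0}{W_{j+1}}[e_j]
\]
if $\bar s_i>0$, and $v_i^0\mapsto V(a_i)$ otherwise. It sends $\varsigma$ to the truncation of $\varsigma-\bar m$. Since $W_j$ grows geometrically, the box is mapped into itself. Brouwer's theorem gives a fixed point, which we now study.

\emph{Step 1: the maximum principle.} Consider a time at which \eqref{tube} holds. Suppose that $z_i=O(\delta^{7/6})$ when $s\le\bar s_i$. Suppose also that the other alive sites have $v_i\lesssim\delta^{2/3}$ and $|a_i-s|\lesssim\delta^{2/3}$. The function $X[\tilde\Psi]$ involves only present and future times, so it is Lipschitz in $x$ at the scale $\xi\gg\Lambda$. It is also equicontinuous in $\sigma$. By \eqref{equi}, \eqref{Psi2} and Lemma~\ref{lem:k},
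\begin{equation}\label{mp}
|\xi^2\Delta\Psi-\tilde\Psi+\bar m|\le\delta/50.
\end{equation}
Evaluating at the extrema of $\Psi$ gives $\|\tilde\Psi\|_\infty\le|\bar m|+\delta/50$. By \eqref{Psi2}, $\xi\|\nabla\Psi\|_\infty\lesssim\|\Psi\|_\infty+\delta^{1/2}$. So the third entry in the definition of $\tilde\Psi$ is not the largest, and $\|\tilde\Psi\|_\infty<\delta$ forces $\tilde\Psi=\Psi$.

At the fixed point, these assumptions hold at $s=0$. The mean of \eqref{mp} gives $|\bar m|\le\delta/10+\delta/50$. Hence $\tilde\Psi(0)=\Psi(0)$ and $|\bar m-\varsigma|\le\delta/50$. If $\bar m\neq0$, the equation for $\varsigma$ would give $\varsigma=-(\delta/10)\operatorname{sign}\bar m$, a contradiction. Therefore $\bar u=\phi$.

\emph{Step 2: continuation.} Let $[0,s_*]$ be the maximal interval on which \eqref{tube} holds, $\|\Psi\|_\infty\le\delta/2$, and $|z_i|\le\delta$ for $s\le\bar s_i$. Proposition~\ref{prop:drop} applies on it, and $\tilde\Psi=\Psi$.

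For $\sigma=a_i-s\ge\delta^{2/3}$, site $i$ is alive and $|r_i/R-P(\sigma)|\lesssim\delta(1+\sigma^{-2/3})$. The difference between \eqref{ode} and \eqref{lin} consists of $o(1)$ and two terms. One is $O(\delta^2(1+\sigma^{-5/3}))$. The other is $(r_i/R-P)(Rc-1)/\beta$. Both have integral $O(\delta^{4/3})$ on unit intervals. So no truncation is active on the steps completed before $s_*$. For $s_j\le s_*$, the fixed-point equation then gives
\[
z_i(s_j)=-\sum_{m\ge j}\frac{W_j}{W_{m+1}}[e_m].
\]
Hence $z_i=O(\delta^{7/6})$ up to $\min(s_*,\bar s_i)$.

For $s>\bar s_i$, \eqref{ode} and \eqref{tube} give $v_i\le C\delta^{2/3}-(s-\bar s_i)/(2\beta)$ while $i$ is alive. So $v_i\lesssim\delta^{2/3}$, and the site dies before $a_i+C\delta^{2/3}$. Step 1 now gives $\|\Psi\|_\infty\le\delta/50$. All the conditions defining $s_*$ are improved, so $s_*=\bar s$.

\emph{Step 3: conclusion.} By \textbf{B2}, \eqref{tube} and \eqref{equi},
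\[
m_\Lambda*e(u)=\frac{2\pi R^2}{d^3}\big(\langle P^2\rangle+O(\delta^{1/3})\big)=\frac{k_\beta\phi}R\big(1+O(\delta^{1/3})\big).
\]
Since $\Lambda\ll R/\sqrt\phi$, this gives \eqref{law}. By \textbf{B1} and \textbf{B2},
\[
|\Phi-m_\Lambda*\Phi|(x)\lesssim\int_{B_\Lambda(x)}\frac{|u(y)-\phi|}{|x-y|}\,dy\lesssim R^2+\alpha^3\Lambda^2\lesssim R^2.
\]
So $|\Phi|\lesssim R^2$. We test $\Delta\Phi=u-\phi$ with $\Phi$ times a squared cutoff, and use $\fint|u|\lesssim\phi$ at the scale $\Lambda$. This gives \eqref{mix}. No parameter depends on $n$. \qed

\subsection{Proof of Theorem~\ref{thm1}}
Extend the solutions periodically and let $n\to\infty$. By \textbf{B1}--\textbf{B3}, they are locally bounded, uniformly in $n$: $u$ in $L^\infty H^1\cap L^2H^2$, $\mu$ in $L^2H^1$, and $F'(u)$ in $L^2$. A subsequence converges in $C_tL^2_{\rm loc}$, locally in time, to a solution. The upper bound in \eqref{law} and the bounds \eqref{mix} pass to the limit by lower semicontinuity. The closeness to balls in \textbf{B1} also passes to the limit. By the Modica-Mortola inequality, each such ball carries energy at least $2\pi r_i^2(1-\bar\eta)$. This gives the lower bound in \eqref{law} at every time. \qed

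\section{Extensions and applications}\label{sec:appl}

\textbf{Optimality of the Kohn-Otto bound.} Let $E$ be the energy per unit volume of a periodic solution, with time counted from $t_0$. The estimate of \cite{KO} implies $T^{-1}\int_0^TE^2\,dt\gtrsim T^{-2/3}$, once $T$ is large compared with the cube of the initial length scale. Theorem~\ref{thm2} gives the reverse inequality at fixed small volume fraction, for $T$ up to a fixed multiple of the volume of the box. The constants and the initial length scale are independent of the box. The factor $\phi$ in \eqref{law} agrees with the sharp-interface bound of \cite{CNO}.

\medskip
\textbf{Size distribution.} By \eqref{equi} and \eqref{tube}, at all times and on every ball of radius $R/\sqrt\phi$, the distribution of $r_i/R$ is close to the law of $P$ under $3e^{-3\sigma}d\sigma$. The mean radius is close to $(3\beta t)^{1/3}$. Since $\beta\in(0,4/27)$ is arbitrary, the coarsening constant of \eqref{CH} depends on the initial data, as it does in the mean-field model \cite{NP}. The classical constant $3\beta=4/9$ is the endpoint of this range.

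\medskip
\textbf{Nonlocal equations.} Fix a torus and the solution $u$ of Theorem~\ref{thm2}. Let $J_\ep$ be the periodized kernels of \cite{DST}. Let $u_\ep$ solve
\[
\partial_tu_\ep=\Delta\mu_\ep,\qquad\mu_\ep=(J_\ep*1)u_\ep-J_\ep*u_\ep+F'(u_\ep),\qquad u_\ep(t_0)=u(t_0).
\]
For small $\ep$, its nonlocal energy per unit volume satisfies \eqref{law}, with $2\vartheta$ in place of $\vartheta$, on the whole time interval of Theorem~\ref{thm2}.

Indeed, by \cite[Theorem 2.3 and Section 6]{DST}, $u_\ep\to u$ in $C_tL^2$ and $\mu_\ep\rightharpoonup\mu$ in $L^2H^1$. By \cite[Lemma 3.3]{DST}, the initial energies converge, and the energies at later times are lower semicontinuous. The energy inequality for $u_\ep$ and the energy identity for $u$ give the opposite inequality. Since the energies are monotone and their limit is continuous, the convergence is uniform. The admissible range of $\ep$ depends on the box, so this statement is weaker than Theorem~\ref{thm2}.

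\section{Conclusions}\label{sec:con}

The Lifshitz-Slyozov law is realized for all times by solutions of the three-dimensional Cahn-Hilliard equation, at fixed interface width and fixed small volume fraction. The proof combines a uniformly local regularity theory for droplets with a choice of their extinction times. Two questions are not settled here. One is whether generic dilute data obey the same law. The other is whether the law holds in the whole space for a fixed nonlocal kernel.

\end{document}
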